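\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fu}{\mathfrak u}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\bs}{\backslash}

\title[Group rings of arithmetic lattices]{Group rings of arithmetic lattices in rank one}
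\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the torsion-free arithmetic lattices in a simple Lie group of real rank one satisfy Kaplansky's zero divisor and unit conjectures over every field, provided that their trace field avoids a finite list. For hyperbolic $3$-manifolds and compact quotients of the complex $2$-ball, we obtain both conjectures outside finitely many arithmetic commensurability classes, and for all but finitely many congruence manifolds. The proof rests on a combination theorem for diffuse groups, which replaces the large systole in the criteria of Delzant and Bowditch by a separation condition on the thin part.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Zero divisors and units}
Let $G$ be a connected, center-free simple Lie group of real rank one, and let $X$ be its symmetric space, scaled to have curvature in $[-4,-1]$. We study the group ring $K\Gamma$ of a torsion-free lattice $\Gamma\subset G$ over a field $K$. Two classical problems, popularized by Kaplansky \cite{Kap}, ask whether the group ring of a torsion-free group is free of zero divisors, and whether its only units are the \emph{trivial} ones $\lambda\gamma$, with $\lambda\in K^\times$ and $\gamma\in\Gamma$. A geometric origin does not guarantee a positive answer: Gardam \cite{Gar} found a non-trivial unit for the fundamental group of a closed flat $3$-manifold.

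Zero divisors have been ruled out for $3$-manifold groups and for virtually compact special groups \cite{KL,FS}, which covers many real hyperbolic lattices. In characteristic zero they have also been ruled out for principal congruence subgroups of suitable level \cite{FL}. To our knowledge the problem has remained open for general lattices acting on the complex, quaternionic and octonionic hyperbolic spaces. The methods just mentioned do not control units, and the unit problem has remained open even for closed arithmetic hyperbolic $3$-manifolds.

Both problems can be approached through a combinatorial property introduced by Bowditch \cite{Bow}. An element $a$ of a finite set $A\subset\Gamma$ is \emph{extremal} if there is no $\gamma\neq1$ such that both $\gamma a$ and $\gamma^{-1}a$ lie in $A$. The group is \emph{diffuse} if every non-empty finite subset has an extremal element. The group rings of a diffuse group have no zero divisors and only trivial units. Delzant \cite{Del} obtained these two conclusions for groups acting on hyperbolic spaces with large translation lengths. Bowditch showed that closed hyperbolic manifolds of injectivity radius greater than $\log(1+\sqrt2)$ have diffuse fundamental group. Kionke and Raimbault \cite{KR} proved that lattices in the classical rank one groups have diffuse subgroups of finite index, and that the group of the Weeks manifold, which is arithmetic, is not diffuse.

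These criteria apply after passing to a cover with large systole, and they give no information on the lattice one started with. For closed arithmetic manifolds, even a uniform positive lower bound on the systole is unknown, and is tied to Lehmer's problem. We show that no such bound is needed.

\begin{maintheorem}\label{thm:fields}
There is a finite set of number fields, depending only on $G$, such that every torsion-free arithmetic lattice $\Gamma\subset G$ whose trace field is not in this set is diffuse. In particular, for every field $K$ the ring $K\Gamma$ has no zero divisors and only trivial units.
\end{maintheorem}

All lattices in $\mathrm{PSp}(n,1)$, $n\ge2$, and in $F_4^{-20}$ are arithmetic \cite{Cor,GS}, so for these groups the theorem concerns all torsion-free lattices. For some symmetric spaces we can narrow down the exceptions further. Commensurability is always understood up to isometries of $X$.

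\begin{maintheorem}\label{thm:classes}
In each of the following families, the manifolds whose fundamental group is not diffuse lie in finitely many commensurability classes:
\begin{enumerate}
\item orientable arithmetic hyperbolic $3$-manifolds;
\item compact arithmetic complex hyperbolic surfaces;
\item finite volume manifolds covered by the octonionic hyperbolic plane.
\end{enumerate}
In the first two families only finitely many congruence manifolds, up to isometry, have a non-diffuse fundamental group.
\end{maintheorem}

The first two cases are instances of a general fact: in closed arithmetic manifolds, the failure of diffuseness always comes from a finite list of totally geodesic submanifolds. We write $\Gamma_Y$ for the stabilizer in $\Gamma$ of a subset $Y\subset X$.

\begin{maintheorem}\label{thm:obstructions}
There is a finite collection $\cF$ of groups, depending only on $G$, with the following property. Let $\Gamma\subset G$ be a torsion-free uniform arithmetic lattice which is not diffuse. Then there is a totally geodesic subspace $Y\subset X$ of dimension at least $3$, possibly $X$ itself, such that $\Gamma_Y\bs Y$ is compact, $\Gamma_Y$ is not diffuse, and $\Gamma_Y$ is isomorphic to a finite index subgroup of a member of $\cF$. If $\Gamma$ is a congruence lattice, then $\Gamma_Y$ is isomorphic to a member of $\cF$.
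\end{maintheorem}

\subsection{Isolating the thin part}
Our main tool is a criterion for diffuseness which tolerates arbitrarily short geodesics. Throughout the paper we put $D=500$. A subset $Z\subset X$ is \emph{$2$-quasiconvex} if every geodesic segment with endpoints in $Z$ stays within distance $2$ of $Z$. We say that a $\Gamma$-invariant family $\cZ$ of non-empty closed $2$-quasiconvex subsets of $X$ is \emph{isolating} if
\begin{enumerate}
\item[(I1)] distinct members of $\cZ$ are at distance at least $D$;
\item[(I2)] if $d(x,\gamma x)<D$ for some $\gamma\in\Gamma\setminus\{1\}$, then $x$ lies in a member of $\cZ$.
\end{enumerate}

\begin{maintheorem}\label{thm:combination}
Let $\Gamma$ act by isometries on a complete simply connected Riemannian manifold of curvature at most $-1$, with an isolating family $\cZ$. If $\Gamma_Z$ is diffuse for every $Z\in\cZ$, then $\Gamma$ is diffuse.
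\end{maintheorem}

For $\cZ=\emptyset$ this is the criterion of Delzant and Bowditch, with a worse constant. Their extremal element is the one that moves a base point farthest. That choice fails in the presence of a short geodesic, because rotating around the geodesic makes the distance oscillate. We collapse the members of $\cZ$, as in Farb's electric geometry \cite{Farb} and the theory of rotating families \cite{DGO}. The oscillations then become exact ties, which we break one at a time along a canonical shortest path. This last step resembles the treatment of groups acting on trees in \cite{Bow,Chi}.

To apply the criterion we need the following description of the thin part.

\begin{maintheorem}\label{thm:thin}
There is a finite collection $\cF$ of groups, depending only on $G$, such that every torsion-free uniform arithmetic lattice $\Gamma\subset G$ has an isolating family in which each stabilizer is either infinite cyclic or of the following form. It equals $\Gamma_Y$ for a totally geodesic subspace $Y$ with $\Gamma_Y\bs Y$ compact, and it is isomorphic to a finite index subgroup of a member of $\cF$, or to a member of $\cF$ if $\Gamma$ is a congruence lattice.
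\end{maintheorem}

When the trace field has large degree, this follows from the arithmetic Margulis lemma of Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR}, a consequence of Breuillard's height gap theorem \cite{Bre}. In bounded degree the short elements can generate non-elementary groups, and we organize these by induction on the dimension of the subspaces they span. Fisher and Hurtado \cite{FH} also combine the arithmetic Margulis lemma with a bounded degree argument, in their work on reflection groups. For forms of $\mathrm{PGL}_2$, a quantitative restriction on the groups generated by short elements is due to Belolipetsky and Hurtado \cite{BH}.

\subsection*{Remarks}
We do not determine the exceptional fields and classes, and we do not decide the two problems for the lattices belonging to them. Exceptions to Theorem \ref{thm:fields} do exist, even to its statement about units; see Section \ref{sec:exceptions}.

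\section{Preliminaries}

\subsection{Diffuse groups}
The next lemma is standard. Its first part, due to Linnell and Witte Morris \cite{LM}, shows that our definition agrees with Bowditch's.

\begin{lemma}\label{lem:diffuse}
Let $\Gamma$ be diffuse.
\begin{enumerate}
\item Every finite $A\subset\Gamma$ with $|A|\ge2$ has at least two extremal elements.
\item For every field $K$, the ring $K\Gamma$ has no zero divisors and only trivial units.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $A$ has only one extremal element. After a right translation it is $1$. If $\gamma^{\pm1}a\in A$, then $(a^{-1}\gamma a)^{\mp1}a^{-1}\in A^{-1}$. So no non-trivial element of $A\cup A^{-1}$ is extremal in this set. Neither is $1$, since $|A|\ge 2$. This contradiction proves (1).

Let $\alpha,\beta\in K\Gamma$ be non-zero, with supports $A,B$. If $ab=a'b'$ with $a,a'\in A$ and $b,b'\in B$, then $\gamma=a'a^{-1}$ satisfies $\gamma ab=a'b$ and $\gamma^{-1}ab=ab'$. Hence an extremal element of $AB$ is a product in only one way, and it lies in the support of $\alpha\beta$. Thus $\alpha\beta\ne0$. If $\alpha\beta=1$, then (1) forces $|AB|=1$, so $|A|=1$.
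\end{proof}

A group with a right-invariant order is diffuse, since the largest element of a finite set is extremal. This applies to $\ZZ$, to the fundamental groups of closed hyperbolic surfaces, orientable or not, and to those of orientable cusped hyperbolic $3$-manifolds \cite{BRW}.

\subsection{Arithmetic lattices}
We identify $G$ with its image in $\GL(\fg)$, where $\fg$ is its real Lie algebra. The following description is standard \cite{BHC,Vin,PR}. An arithmetic lattice $\Gamma\subset G$ has a \emph{trace field} $k$, which is a number field contained in $\RR$, or in $\CC$ if $G=\PSL_2(\CC)$. We call $[k:\QQ]$ the \emph{degree} of $\Gamma$. There is a $k$-form $\fq\subset\fg$ of the Lie algebra such that
\[
\fq\otimes_\QQ\RR=\fg\oplus\fu
\]
with $\fu$ compact semisimple or zero, and $\Gamma$ has finite index in the stabilizer $G_L$ of a $\ZZ$-lattice $L\subset\fq$. Let $\bG$ be the identity component of the $\QQ$-group $\Aut(\fq)$. The lattice $\Gamma$ is uniform exactly when $\bG$ is anisotropic, and then $\Gamma$ has no non-trivial unipotent element. If $\Gamma$ is not uniform then $\fu=0$, so $k=\QQ$ unless $G=\PSL_2(\CC)$.

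Let $\widetilde\bG$ be the simply connected cover of $\bG$. We call $\Gamma$ a \emph{congruence lattice} if it contains the image of a congruence subgroup of $\widetilde\bG(\QQ)$. The group $G_L$ is one, so every arithmetic lattice has finite index in a congruence lattice.

We will use the arithmetic Margulis lemma in this form.

\begin{theorem}[{\cite[Theorem 3.1]{FHR}}]\label{thm:AML}
There is $\varepsilon=\varepsilon(G)>0$ such that, for every arithmetic lattice $\Gamma\subset G$ of degree $n$ and every $x\in X$, the elements of $\Gamma$ moving $x$ by at most $\varepsilon n$ generate a virtually nilpotent group.
\end{theorem}

For a subgroup $\Lambda\subset G$, let $H_\Lambda$ be the identity component, in the usual topology, of its real Zariski closure in $\GL(\fg)$. The point of the next lemma is that the group $\Lambda^\sharp$ depends on $\Lambda$ alone, and not on the ambient lattice.

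\begin{lemma}\label{lem:hull}
Let $\Lambda$ be a subgroup of a uniform arithmetic lattice in $G$. Then its Zariski closure is reductive. Moreover, one can attach to $\Lambda$ a cocompact subgroup $\Lambda^\sharp$ of $[H_\Lambda,H_\Lambda]$ so that:
\begin{enumerate}
\item every uniform congruence lattice containing $\Lambda$ contains $\Lambda^\sharp$;
\item if $T\in\GL(\fg)$ conjugates $\Lambda$ to another such subgroup $\Lambda'$, then it conjugates $\Lambda^\sharp$ to $\Lambda'^\sharp$.
\end{enumerate}
\end{lemma}

\begin{proof}
The algebra $\QQ[\Lambda]\subset\operatorname{End}(\fg)$ spanned by $\Lambda$ acts faithfully on $\fq$, so it has finite dimension. Let $\bH$ be the Zariski closure of $\Lambda$ in the $\QQ$-group of units of this algebra. It is also the Zariski closure of $\Lambda$ in $\Aut(\fq)$. As $\bG$ is anisotropic, $\bH^\circ$ is reductive and anisotropic. Restriction to the summand $\fg$ of $\fq\otimes\RR$ maps $\bH(\RR)^\circ$ onto $H_\Lambda$, which gives the first assertion.

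Let $\widetilde\bH$ be the simply connected cover of the derived group of $\bH^\circ$, and let $\widetilde\Lambda\subset\widetilde\bH(\QQ)$ be the preimage of $\Lambda$. Let $\Theta$ be the closure of $\widetilde\Lambda$ in $\widetilde\bH(\QQ)$ for the congruence topology. We define $\Lambda^\sharp$ as the image of $\Theta$ in $\QQ[\Lambda]$. This construction only uses the pair $(\QQ[\Lambda],\Lambda)$, so (2) holds.

The group $\widetilde\Lambda$ preserves $L$, so it lies in an arithmetic subgroup. It is Zariski dense in $\widetilde\bH$, because the commutator map of $\bH^\circ$ lifts to a $\QQ$-morphism with values in $\widetilde\bH$. By strong approximation \cite{Wei,Nor}, a Zariski dense subgroup of an arithmetic subgroup of a simply connected semisimple $\QQ$-group has open closure in the group of finite adelic points. Hence $\Theta$ contains a congruence subgroup. This subgroup is cocompact in $\widetilde\bH(\RR)$, since $\widetilde\bH$ is anisotropic. The connected group $\widetilde\bH(\RR)$ maps onto $[H_\Lambda,H_\Lambda]$, so $\Lambda^\sharp$ is cocompact there.

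Finally, let $\Delta\supset\Lambda$ be a uniform congruence lattice, with associated group $\bG$. The map $\widetilde\bH\to\bG$ lifts to $\widetilde\bG$. The preimage of $\Delta$ in $\widetilde\bG(\QQ)$ is open, hence closed, for the congruence topology. It contains the image of $\widetilde\Lambda$, hence that of $\Theta$. This proves (1).
\end{proof}

\subsection{Lattices of bounded degree}

\begin{lemma}\label{lem:bounded}
Fix $n\ge1$ and $R>0$, and let $\Delta$ range over all uniform arithmetic lattices of degree at most $n$ in $G$.
\begin{enumerate}
\item The elements of the groups $\Delta$ which move some point by at most $R$ have finitely many characteristic polynomials on $\fg$.
\item The translation lengths of the hyperbolic elements of the groups $\Delta$ have a positive lower bound.
\item The subgroups of the groups $\Delta$ generated by elements moving a common point by at most $R$ form finitely many conjugacy classes under $\GL(\fg)$.
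\end{enumerate}
\end{lemma}

\begin{proof}
Fix $x_0\in X$ and consider the compact set $\Omega_R=\{g\in G: d(x_0,gx_0)\le R\}$. Our class of lattices is closed under conjugation, so in (1) and (3) we may assume that the elements in question lie in $\Omega_R$. The characteristic polynomial of $\gamma\in\Delta\cap\Omega_R$ on $L$ is monic and integral, of degree at most $n\dim\fg$. Its roots are bounded, as those coming from $\fu$ have modulus one. This gives (1). The translation length is determined by the spectral radius on $\fg$, so (2) follows.

By (1), there is a neighborhood of $1$ in $G$ which meets every $\Delta$ only in unipotent elements, hence only in $1$. So $|\Delta\cap\Omega_R|$ is bounded, and the groups in (3) have generating sets of bounded size in $\Omega_R$. They act semisimply on $\fg$ by Lemma \ref{lem:hull}. A semisimple tuple of real matrices is determined, up to simultaneous conjugation, by the traces of its products of bounded length \cite{Pro}. By (1), these traces take finitely many values.
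\end{proof}

\section{A combination theorem}

In this section we prove Theorem \ref{thm:combination}. Here $X$ is any complete simply connected manifold of curvature at most $-1$, and $\cZ$ is an isolating family for $\Gamma$. If $\cZ$ covers $X$, then $\cZ=\{X\}$ by connectedness and there is nothing to prove. So we fix a point $o$ lying in no member of $\cZ$. Its stabilizer is trivial by (I2).

We use two consequences of comparison with the hyperbolic plane. Each side of a geodesic triangle lies within distance $1$ of the union of the other two. A geodesic segment at distance at least $\rho>0$ from a point $z$ is seen from $z$ under an angle of at most $4\arctan(e^{-\rho})\le4e^{-\rho}$.

By a \emph{foot} of $x$ on a closed set $Z$ we mean any point of $Z$ nearest to $x$.

\begin{lemma}\label{lem:feet}
Let $Z$ be closed and $2$-quasiconvex, and let $p,q$ be feet of $x,y$ on $Z$.
\begin{enumerate}
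\item If $d(p,q)\ge14$, then $[p,q]$ lies within distance $9$ of $[x,y]$.
\item If $Z\in\cZ$ and $x\notin Z$, then $d(p,\gamma p)\ge D$ for all $\gamma\ne1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u\in[p,q]$ be at distance at least $7$ from both ends. It is within distance $2$ of a point $v$ of $[p,x]\cup[x,y]\cup[y,q]$. If $v\in[p,x]$, then $d(v,p)=d(v,Z)\le4$, so $d(u,p)\le6$, which is false. Likewise $v\notin[y,q]$. So $v\in[x,y]$, and (1) follows.

For (2), the points of $[x,p)$ close to $p$ lie in no member of $\cZ$, by (I1). Apply (I2) to them and pass to the limit.
\end{proof}

\subsection{Chains}
A \emph{chain} from $x$ to $y$ is a sequence $(Z_1,\dots,Z_m)$ of members of $\cZ$, with $m\ge0$ and consecutive terms distinct. We put $Z_0=\{x\}$ and $Z_{m+1}=\{y\}$, and define the \emph{length} of the chain as $\sum_{i=0}^m d(Z_i,Z_{i+1})$. The infimum $\hat d(x,y)$ of these lengths is a $\Gamma$-invariant pseudo-metric with $\hat d\le d$. A chain of length $\hat d(x,y)$ is \emph{minimal}. A minimal chain has no repeated term, as deleting a loop would shorten it.

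Given a chain of length less than $\hat d(x,y)+1$, choose geodesic segments $\sigma_i$ from $Z_i$ to $Z_{i+1}$ of total length less than $\hat d(x,y)+1$. We call
\[
\sigma_0,\ Z_1,\ \sigma_1,\ \dots,\ Z_m,\ \sigma_m
\]
the \emph{pieces} of a \emph{route} from $x$ to $y$. The inner segments $\sigma_1,\dots,\sigma_{m-1}$ have length at least $D$. For points $u,v$ on given pieces, let $t(u,v)$ be the total length of the parts of the $\sigma_i$ lying between them. Then $\hat d(x,u)\le t(x,u)$ and $\hat d(u,y)\le t(u,y)$. Together with the triangle inequality this gives
\begin{equation}\label{eq:route}
t(u,v)\le\hat d(u,v)+1,\qquad \hat d(x,u)+\hat d(u,y)\le\hat d(x,y)+1.
\end{equation}

\begin{lemma}\label{lem:track}
Every point of $[x,y]$ is within distance $10$ of any route from $x$ to $y$. The set of minimal chains from $x$ to $y$ is finite and non-empty.
\end{lemma}

\begin{proof}
Let $z\in[x,y]$ and $\rho\ge1$. By \eqref{eq:route}, at most $(2\rho+1)/D$ segments lie strictly between the first and the last piece meeting the ball $B(z,\rho)$. So at most $3+2(2\rho+1)/D\le\rho+3$ pieces meet this ball.

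Suppose that all pieces are at distance at least $10$ from $z$. Replace each $Z_i$ by the geodesic joining the end of $\sigma_{i-1}$ to the start of $\sigma_i$, which stays within distance $2$ of $Z_i$. We get a broken geodesic from $x$ to $y$. Adding up the angles under which its sides are seen from $z$, we find
\[
\pi=\angle_z(x,y)\le\sum_{j\ge10}(j+4)\cdot4e^{2-j}<1.
\]
This contradiction proves the first assertion.

Now fix $1\le i\le m$. The points of $[x,y]$ within distance $10$ of the pieces up to $Z_i$, and those within distance $10$ of the pieces from $Z_i$ on, form two non-empty closed sets covering $[x,y]$. Let $z$ lie in both, and let $u,v$ be the corresponding points of the route. Then $t(u,v)\le21<D$, so $u$ lies in $Z_i$ or on $\sigma_{i-1}$, within distance $21$ of $Z_i$. Hence $d(z,Z_i)\le31$.

By (I1), only finitely many members of $\cZ$ come within distance $31$ of $[x,y]$. Also $(m-1)D\le\hat d(x,y)+1$. So only finitely many chains have length less than $\hat d(x,y)+1$, which gives the second assertion.
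\end{proof}

\begin{lemma}\label{lem:omit}
Suppose that some minimal chain from $x$ to $y$ omits $Z\in\cZ$. Then any feet $p,q$ of $x,y$ on $Z$ satisfy $d(p,q)\le80$.
\end{lemma}

\begin{proof}
We may assume that $d(p,q)\ge14$. Take a route along the given chain. By Lemmas \ref{lem:feet} and \ref{lem:track}, it has points $u,v$ within distance $19$ of $p,q$. By (I1) they lie on segments. We have $\hat d(u,v)\le38$, so $t(u,v)\le39$. If $u$ and $v$ were on different segments, then some $Z_i\ne Z$ would lie between them, and we would have $t(u,v)\ge D-19$. So they are on the same segment, and $d(p,q)\le39+38$.
\end{proof}

The elements which stabilize no member of $\cZ$ are dealt with by the argument of Delzant and Bowditch, applied to $\hat d$.

\begin{lemma}\label{lem:loxo}
Suppose that $\gamma\ne1$ stabilizes no member of $\cZ$. Then for all $y\in X$,
\[
\max\bigl(\hat d(o,\gamma y),\hat d(o,\gamma^{-1}y)\bigr)>\hat d(o,y).
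\]
\end{lemma}

\begin{proof}
We first check that $\hat d(z,\gamma z)\ge D$ for all $z$. A chain from $z$ to $\gamma z$ of length less than $D$ has at most one term. If it is empty, then $z$ lies in some $Z\in\cZ$ by (I2). Otherwise let $Z$ be its term. In both cases $d(z,Z)+d(Z,\gamma z)<D$. So $d(Z,\gamma Z)<D$ and $\gamma Z=Z$, a contradiction.

In particular $\gamma$ is hyperbolic, with translation length at least $D$. Let $p,q$ be the feet of $o,y$ on its axis. Replacing $\gamma$ by $\gamma^{-1}$ if necessary, we may assume that $q\in[p,\gamma q]$. By Lemma \ref{lem:feet}, the point $q$ is within distance $9$ of $[o,\gamma y]$, and $\gamma q$ is within distance $9$ of $[q,\gamma y]$. Applying Lemma \ref{lem:track} and \eqref{eq:route} twice gives
\begin{align*}
\hat d(o,\gamma y)&\ge\hat d(o,q)+\hat d(q,\gamma y)-39\\
&\ge\hat d(o,q)+\hat d(q,\gamma q)+\hat d(\gamma q,\gamma y)-78\ \ge\ \hat d(o,y)+D-78.\qedhere
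\end{align*}
\end{proof}

\subsection{Canonical chains}
From now on we consider chains from $o$ to points of $\Gamma o$. The \emph{type} of such a chain is the sequence of $\Gamma$-orbits of the pairs $(Z_i,Z_{i+1})$, for $0\le i\le m$. Since $o$ has trivial stabilizer, the type determines $Z_1$.

\begin{lemma}\label{lem:unique}
Let $(Z_1,\dots,Z_m)$ be a minimal chain from $o$ to $y\in\Gamma o$.
\begin{enumerate}
\item For $1\le i\le m$, every foot on $Z_i$ of a point of $Z_{i+1}$ is within distance $80$ of every foot of $y$ on $Z_i$.
\item For $1\le i\le m$, no non-trivial element stabilizes both $Z_i$ and $Z_{i+1}$.
\item No other minimal chain from $o$ to $y$ has the same type.
\end{enumerate}
\end{lemma}

\begin{proof}
For $w\in Z_{i+1}$, the chain $(Z_{i+1},\dots,Z_m)$ from $w$ to $y$, which is empty if $i=m$, is minimal and omits $Z_i$. So (1) follows from Lemma \ref{lem:omit}.

Let $(Z'_1,\dots,Z'_m)$ be a minimal chain from $o$ to $y$, and suppose that $Z_i'=Z_i$ and $Z'_{i+1}=\gamma Z_{i+1}$ with $\gamma\in\Gamma_{Z_i}$. Let $p$ be a foot on $Z_i$ of a point of $Z_{i+1}$. By (1) applied to both chains, $d(p,\gamma p)\le160$. So $\gamma=1$ by Lemma \ref{lem:feet}(2). Taking the two chains equal gives (2), and induction on $i$ gives (3).
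\end{proof}

Choose any total order on the set of types. The \emph{weight} of a chain is the pair (length, type), and weights are ordered lexicographically. By Lemmas \ref{lem:track} and \ref{lem:unique}, for each $y\in\Gamma o$ there is a unique chain $c(y)$ of least weight from $o$ to $y$. We denote its weight by $\wt(y)$.

A chain $(Z_1,\dots,Z_m)$ from $o$ to $y$ can be \emph{rotated at $Z_i$} by any $\gamma\in\Gamma_{Z_i}$. The result is the chain
\[
(Z_1,\dots,Z_i,\gamma Z_{i+1},\dots,\gamma Z_m)
\]
from $o$ to $\gamma y$, and it has the same weight. We now show that, with at most one exception, the rotations of a canonical chain at $Z_i$ are canonical.

Fix a foot $o_Z$ of $o$ on each $Z\in\cZ$. A non-empty set $W$ disjoint from $Z$ \emph{faces $o$ at $Z$} if every foot on $Z$ of every point of $W$ is within distance $160$ of $o_Z$. Since $320<D$, Lemma \ref{lem:feet}(2) shows that, for $\gamma\in\Gamma_Z$,
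\begin{equation}\label{eq:face}
\text{if $W$ and $\gamma W$ both face $o$ at $Z$, then $\gamma=1$.}
\end{equation}

\begin{lemma}\label{lem:rotate}
Let $y\in\Gamma o$, $c(y)=(Z_1,\dots,Z_m)$, $Z\in\cZ$ and $\gamma\in\Gamma_Z\setminus\{1\}$.
\begin{enumerate}
\item If $c(y)$ omits $Z$, then $\wt(\gamma y)>\wt(y)$.
\item If $Z=Z_i$ and $\gamma Z_{i+1}$ does not face $o$ at $Z$, then $c(\gamma y)$ is the rotation of $c(y)$ at $Z$ by $\gamma$. In particular $\wt(\gamma y)=\wt(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (1), the set $\{y\}$ faces $o$ at $Z$ by Lemma \ref{lem:omit}. By \eqref{eq:face} the set $\{\gamma y\}$ does not, so $c(\gamma y)$ contains $Z$. Rotating $c(\gamma y)$ at $Z$ by $\gamma^{-1}$ gives a chain to $y$ of weight $\wt(\gamma y)$. It contains $Z$, so it is not $c(y)$, and its weight is strictly larger than $\wt(y)$.

In case (2), suppose that $c(\gamma y)$ omits $Z$. Then the feet of $\gamma y$ on $Z$ are within distance $80$ of $o_Z$. By Lemma \ref{lem:unique}(1), translated by $\gamma$, the set $\gamma Z_{i+1}$ then faces $o$ at $Z$, contrary to our assumption. So $c(\gamma y)$ contains $Z$, and rotating it by $\gamma^{-1}$ gives $\wt(y)\le\wt(\gamma y)$. The rotation of $c(y)$ by $\gamma$ is a chain to $\gamma y$ of weight $\wt(y)$, so it must be $c(\gamma y)$.
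\end{proof}

\subsection{Proof of Theorem \ref{thm:combination}}
Let $A\subset\Gamma$ be finite and non-empty, and let $A_1$ be the set of $a\in A$ for which $\wt(ao)$ is maximal. The chains $c(ao)$, for $a\in A_1$, all have the same type. So they have the same number $m$ of terms and the same set $Z_1$.

We choose $Z_2,\dots,Z_{m+1}$ inductively. Let $1\le i\le m$, and suppose that the set $A_i$ of those $a\in A_1$ for which $c(ao)$ begins with $Z_1,\dots,Z_i$ is non-empty. Let $N_i$ be the collection of sets which follow $Z_i$ in these chains; for $i=m$ these are the singletons $\{ao\}$. Since the types agree, $N_i$ lies in a single $\Gamma_{Z_i}$-orbit $O_i$. By Lemma \ref{lem:unique}(2) we can identify $O_i$ with the diffuse group $\Gamma_{Z_i}$, acting on itself on the left.

By \eqref{eq:face}, at most one element of $O_i$ faces $o$ at $Z_i$. Let $N_i^+$ be $N_i$ together with this element, if it exists. If $N_i^+\ne N_i$, then $N_i^+$ has two extremal elements by Lemma \ref{lem:diffuse}. So in every case $N_i^+$ has an extremal element belonging to $N_i$, and we take it as $Z_{i+1}$.

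At the end we have $Z_{m+1}=\{ao\}$ for some $a\in A_1$ with $c(ao)=(Z_1,\dots,Z_m)$. We claim that $a$ is extremal in $A$. Suppose that $\gamma\neq1$ and that both $\gamma a$ and $\gamma^{-1}a$ lie in $A$. Then $\wt(\gamma^{\pm1}ao)\le\wt(ao)$. By Lemma \ref{lem:loxo}, $\gamma$ stabilizes some $Z\in\cZ$. By Lemma \ref{lem:rotate}(1), we have $Z=Z_i$ for some $1\le i\le m$.

Let $\eta\in\{\gamma,\gamma^{-1}\}$. If $\eta Z_{i+1}$ faces $o$ at $Z_i$, it lies in $N_i^+$ by definition. If it does not, then Lemma \ref{lem:rotate}(2) shows that $\eta a\in A_i$ and $\eta Z_{i+1}\in N_i$. So both $\gamma Z_{i+1}$ and $\gamma^{-1}Z_{i+1}$ lie in $N_i^+$, which contradicts the choice of $Z_{i+1}$. \qed

\section{Structure of the thin part}

We return to the symmetric space $X$ of $G$ and prove Theorem \ref{thm:thin}. Fix an integer $n_0\ge3D/\varepsilon$, with $\varepsilon$ as in Theorem \ref{thm:AML}. In a torsion-free uniform lattice every non-trivial element is hyperbolic, and the stabilizer of its axis is infinite cyclic.

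\subsection{Large degree}

\begin{proposition}\label{prop:large}
A torsion-free uniform arithmetic lattice $\Gamma\subset G$ of degree greater than $n_0$ has an isolating family with infinite cyclic stabilizers. In particular it is diffuse.
\end{proposition}

\begin{proof}
For each axis $\alpha$ of a non-trivial element of translation length at most $D$, put
\[
Z_\alpha=\{x\in X: d(x,\gamma x)\le D\text{ for some }\gamma\in\Gamma_\alpha\setminus\{1\}\}.
\]
This set is closed, since the action is proper. It is a union of convex sets containing $\alpha$, so it is $2$-quasiconvex. The family of all $Z_\alpha$ is $\Gamma$-invariant and satisfies (I2).

Suppose that $d(Z_\alpha,Z_\beta)<D$. Then there are non-trivial elements of $\Gamma_\alpha$ and of $\Gamma_\beta$ which move a common point by at most $3D$. By Theorem \ref{thm:AML} they generate a virtually nilpotent group, so $\alpha=\beta$. This proves (I1), and shows that the stabilizer of $Z_\alpha$ is $\Gamma_\alpha$. The last assertion follows from Theorem \ref{thm:combination}.
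\end{proof}

\subsection{Bounded degree}
By a \emph{subspace} we mean a complete connected totally geodesic submanifold of $X$ of positive dimension. Given a lattice $\Delta$, a subspace $Y$ is \emph{$R$-cobounded} if $\Delta_Y\bs Y$ has diameter at most $R$. In that case, for any $x\in Y$, the group $\Delta_Y$ is generated by its elements moving $x$ by at most $2R+1$.

\begin{lemma}\label{lem:join}
For every $R>0$ there is $f(R)\ge R$ with the following property. Let $\Delta\subset G$ be a uniform congruence lattice of degree at most $n_0$. Then any two distinct $R$-cobounded subspaces at distance less than $R$ lie in a common $f(R)$-cobounded subspace.
\end{lemma}

\begin{proof}
Let $Y_1,Y_2$ be the subspaces and put $\Lambda=\langle\Delta_{Y_1},\Delta_{Y_2}\rangle$. Its Zariski closure is reductive by Lemma \ref{lem:hull}, hence stable under a Cartan involution \cite{Mos}. So $H_\Lambda$ has a totally geodesic orbit $Y$, and it contains the transvections of $Y$.

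A finite index subgroup of $\Lambda$ lies in $H_\Lambda$, so the limit set of $\Lambda$ is contained in $\partial Y$. This limit set contains $\partial Y_1$ and $\partial Y_2$. Hence $Y\supset Y_1\cup Y_2$, and $\dim Y\ge2$. Thus $Y$ is a negatively curved symmetric space, and $H_\Lambda$ maps onto the simple group $\operatorname{Isom}(Y)^\circ$ with compact kernel. In particular $[H_\Lambda,H_\Lambda]$ is transitive on $Y$. By Lemma \ref{lem:hull}, the group $\Lambda^\sharp$ is contained in $\Delta_Y$ and acts cocompactly on $Y$.

It remains to bound the diameter of $\Lambda^\sharp\bs Y$. The group $\Lambda$ is generated by elements moving a point of $Y_1$ by at most $4R+1$. By Lemmas \ref{lem:bounded}(3) and \ref{lem:hull}(2), the pair $(H_\Lambda,\Lambda^\sharp)$ belongs to one of finitely many isomorphism classes, depending only on $R$ and $G$. This pair determines $\Lambda^\sharp\bs Y$ up to scaling, because the kernel of the action on $Y$ is the largest compact normal subgroup of $H_\Lambda$. The curvature of $Y$ lies in $[-4,-1]$, so the scale is determined up to a factor of $2$.
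\end{proof}

\begin{proposition}\label{prop:separated}
For every $R_1>0$ there is $R_*>0$ with the following property. Each uniform congruence lattice $\Delta\subset G$ of degree at most $n_0$ preserves a family $\mathcal Y$ of $R_*$-cobounded subspaces, at mutual distance at least $R_1$, such that every $R_1$-cobounded geodesic lies in a member of $\mathcal Y$.
\end{proposition}

\begin{proof}
Put $R_{j+1}=f(R_j)$ and $R_*=R_{\dim X}$. Call a subspace of dimension $j$ \emph{special} if it is $R_j$-cobounded, and let $\mathcal Y$ consist of the special subspaces which are maximal for inclusion. Only the separation needs proof.

Suppose that $Y_1\ne Y_2$ in $\mathcal Y$ are at distance less than $R_1$, with $j=\dim Y_1\ge\dim Y_2$. Both are $R_j$-cobounded, so by Lemma \ref{lem:join} they lie in an $R_{j+1}$-cobounded subspace $Y$. Since $Y_2\not\subset Y_1$, we have $\dim Y\ge j+1$. So $Y$ is special, which contradicts the maximality of $Y_1$.
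\end{proof}

\subsection{Proof of Theorem \ref{thm:thin}}
By Proposition \ref{prop:large} we may assume that $\Gamma$ has degree at most $n_0$. Let $\ell_0$ be the lower bound for translation lengths given by Lemma \ref{lem:bounded}(2), and put $s=\lceil14/\ell_0\rceil$ and $\rho=sD+9$.

Suppose that $\gamma\in\Gamma\setminus\{1\}$ and $d(x,\gamma x)<D$. The feet of $x$ and $\gamma^sx$ on the axis of $\gamma$ are at least $14$ apart, so by Lemma \ref{lem:feet}(1) they lie within distance $9$ of $[x,\gamma^sx]$. Hence $x$ is within distance $\rho$ of the axis.

Let $\Delta\supset\Gamma$ be a congruence lattice, with $\Delta=\Gamma$ if $\Gamma$ is itself one. The axis above is $D$-cobounded for $\Delta$. Apply Proposition \ref{prop:separated} with $R_1=D+2\rho$, and let $\cZ$ consist of the closed $\rho$-neighborhoods of the members of $\mathcal Y$. These sets are convex and satisfy (I1) and (I2). The stabilizer in $\Gamma$ of the neighborhood of $Y$ is $\Gamma_Y$, which has finite index in $\Delta_Y$ and therefore acts cocompactly on $Y$.

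Finally, $\Delta_Y$ is generated by elements moving a common point by at most $2R_*+1$. By Lemma \ref{lem:bounded}(3) such groups form finitely many isomorphism classes, and we let $\cF$ be a set of representatives. \qed

\section{Diffuse lattices}

We can now deduce the results stated at the beginning of the paper.

\begin{proof}[Proof of Theorem \ref{thm:obstructions}]
Take the isolating family given by Theorem \ref{thm:thin}. By Theorem \ref{thm:combination}, one of its stabilizers is not diffuse. Cyclic groups and closed hyperbolic surface groups are diffuse, so this stabilizer is a group $\Gamma_Y$ with $\dim Y\ge3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:classes}, cases (1) and (2)]
Orientable cusped hyperbolic $3$-manifolds have diffuse fundamental group, so we only need to consider uniform lattices. Neither real hyperbolic $3$-space nor the complex hyperbolic plane has a proper totally geodesic subspace of real dimension at least $3$. By Theorem \ref{thm:obstructions}, a non-diffuse $\Gamma$ is therefore isomorphic to a finite index subgroup of a member of $\cF$, and to a member of $\cF$ in the congruence case. Mostow rigidity gives both finiteness statements.
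\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fields}]
The case $G=\PSL_2(\CC)$ follows from Theorem \ref{thm:classes}(1). For the other groups the non-uniform lattices have trace field $\QQ$, so let $\Gamma$ be uniform and not diffuse, with trace field $k\subset\RR$. Its degree is at most $n_0$ by Proposition \ref{prop:large}. By Theorem \ref{thm:combination} the empty family is not isolating, so some $\gamma\in\Gamma\setminus\{1\}$ has translation length less than $D$. By Lemma \ref{lem:bounded}(1), its characteristic polynomial belongs to a finite set depending only on $G$.

This polynomial determines $k$. Indeed, $\gamma$ has an eigenvalue of modulus greater than one, so there is $j\ge1$ such that $\tau=\tr(\gamma^j)\in k$ satisfies $|\tau|>\dim\fg$. Every non-identity embedding of $k$ corresponds to a compact factor of $\fq\otimes_\QQ\RR$, so it sends $\tau$ to a number of modulus at most $\dim\fg$. Hence no such embedding fixes $\tau$, and $k=\QQ(\tau)$.

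The statement about $K\Gamma$ follows from Lemma \ref{lem:diffuse}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:classes}, case (3)]
Lattices in $F_4^{-20}$ are arithmetic \cite{Cor,GS}. By the Hasse principle \cite[Theorem 6.6]{PR}, a form of $F_4$ over a number field is determined by its real localizations. So the field $k\subset\RR$ determines $\fq$ up to isomorphism, and with it the commensurability class. We conclude by Theorem \ref{thm:fields}.
\end{proof}

\subsection{The exceptions}\label{sec:exceptions}
The Weeks manifold shows that the exceptional set in Theorem \ref{thm:classes}(1) is not empty \cite{KR}. In dimension four the conclusion about units can fail as well. Sell \cite{Sel} showed that each of the infinitely many commensurability classes of cusped arithmetic hyperbolic $4$-manifolds contains a manifold with a Hantzsche--Wendt cusp. Its cusp group is the group of Gardam's counterexample \cite{Gar}. All these lattices have trace field $\QQ$. So the finite set of fields in Theorem \ref{thm:fields} cannot be dropped, and in general it cannot be replaced by a finite set of commensurability classes.

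\begin{thebibliography}{99}

\bibitem{BH} M.~Belolipetsky and S.~Hurtado, \emph{The strong height gap theorem for $\mathrm{PGL}_2$}, preprint, 2025.

\bibitem{BHC} A.~Borel and Harish-Chandra, \emph{Arithmetic subgroups of algebraic groups}, Ann. of Math. 75 (1962), 485--535.

\bibitem{Bow} B.~H. Bowditch, \emph{A variation on the unique product property}, J. London Math. Soc. 62 (2000), 813--826.

\bibitem{BRW} S.~Boyer, D.~Rolfsen and B.~Wiest, \emph{Orderable $3$-manifold groups}, Ann. Inst. Fourier 55 (2005), 243--288.

\bibitem{Bre} E.~Breuillard, \emph{A height gap theorem for finite subsets of $\mathrm{GL}_d(\overline{\mathbb Q})$ and nonamenable subgroups}, Ann. of Math. 174 (2011), 1057--1110.

\bibitem{Chi} I.~M. Chiswell, \emph{Locally invariant orders on groups}, Internat. J. Algebra Comput. 16 (2006), 1161--1179.

\bibitem{Cor} K.~Corlette, \emph{Archimedean superrigidity and hyperbolic geometry}, Ann. of Math. 135 (1992), 165--182.

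\bibitem{DGO} F.~Dahmani, V.~Guirardel and D.~Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. 245 (2017).

\bibitem{Del} T.~Delzant, \emph{Sur l'anneau d'un groupe hyperbolique}, C. R. Acad. Sci. Paris S\'er. I Math. 324 (1997), 381--384.

\bibitem{Farb} B.~Farb, \emph{Relatively hyperbolic groups}, Geom. Funct. Anal. 8 (1998), 810--840.

\bibitem{FL} D.~R. Farkas and P.~A. Linnell, \emph{Congruence subgroups and the Atiyah conjecture}, Contemp. Math. 420 (2006), 89--102.

\bibitem{FH} D.~Fisher and S.~Hurtado, \emph{A new proof of finiteness of maximal arithmetic reflection groups}, Ann. H. Lebesgue 6 (2023), 151--159.

\bibitem{FS} S.~P. Fisher and P.~S\'anchez-Peralta, \emph{Division rings for group algebras of virtually compact special groups and $3$-manifold groups}, arXiv preprint, 2023.

\bibitem{FHR} M.~Fr\k{a}czyk, S.~Hurtado and J.~Raimbault, \emph{Topological complexity of arithmetic locally symmetric spaces}, arXiv preprint, 2022.

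\bibitem{Gar} G.~Gardam, \emph{A counterexample to the unit conjecture for group rings}, Ann. of Math. 194 (2021), 967--979.

\bibitem{GS} M.~Gromov and R.~Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES 76 (1992), 165--246.

\bibitem{Kap} I.~Kaplansky, \emph{``Problems in the theory of rings'' revisited}, Amer. Math. Monthly 77 (1970), 445--454.

\bibitem{KL} D.~Kielak and M.~Linton, \emph{Group rings of three-manifold groups}, Proc. Amer. Math. Soc. 152 (2024).

\bibitem{KR} S.~Kionke and J.~Raimbault, \emph{On geometric aspects of diffuse groups}, with an appendix by N.~Dunfield, Doc. Math. 21 (2016), 873--915.

\bibitem{LM} P.~Linnell and D.~Witte Morris, \emph{Amenable groups with a locally invariant order are locally indicable}, Groups Geom. Dyn. 8 (2014), 467--478.

\bibitem{Mos} G.~D. Mostow, \emph{Self-adjoint groups}, Ann. of Math. 62 (1955), 44--55.

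\bibitem{Nor} M.~V. Nori, \emph{On subgroups of $\mathrm{GL}_n(\mathbb F_p)$}, Invent. Math. 88 (1987), 257--275.

\bibitem{PR} V.~Platonov and A.~Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem{Pro} C.~Procesi, \emph{The invariant theory of $n\times n$ matrices}, Adv. Math. 19 (1976), 306--381.

\bibitem{Sel} C.~Sell, \emph{Cusps and commensurability classes of hyperbolic $4$-manifolds}, Algebr. Geom. Topol. 23 (2023).

\bibitem{Vin} E.~B. Vinberg, \emph{Rings of definition of dense subgroups of semisimple linear groups}, Math. USSR Izv. 5 (1971), 45--55.

\bibitem{Wei} B.~Weisfeiler, \emph{Strong approximation for Zariski-dense subgroups of semi-simple algebraic groups}, Ann. of Math. 120 (1984), 271--315.

\end{thebibliography}
\end{document}
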